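\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\textbf{Remark}}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\bn}{\mathbf n}
\newcommand{\bN}{\mathbf N}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\allowdisplaybreaks

\begin{document}

\title{\textbf{On the critical exponent of maximal operators associated with surfaces of finite type in $\R^3$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We determine, up to the endpoint, the range of $p$ for which the maximal operator along a smooth surface of finite type in $\R^3$ is bounded on $L^p$. The dilation set is arbitrary, and neither analyticity nor transversality is assumed. The critical exponent is the one obtained by testing on characteristic functions of symmetric convex bodies, as predicted by the geometric conjecture of Buschenhenke, Ikromov and M\"uller. It depends on the dilation set only through its covering numbers.

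\section{Introduction}

The $L^p$ behaviour of maximal averages over dilates of a surface depends on the curvature of the surface, on its position relative to the origin, and on the size of the set of dilations. In this paper we treat the three together in $\R^3$.

Let $S\subset\R^3$ be a smooth surface and $\mu=\psi\,dS$, where $0\le\psi\in C_c^\infty(S)$. We assume that $S$ is of \emph{finite type}: it has finite order of contact with each of its tangent planes. We call $S$ \emph{transversal} if no tangent plane passes through the origin. For a measure $\nu$, let $\nu_t$ be its image under $z\mapsto tz$. Given a nonempty set $\cE\subset(0,\infty)$, define
\[
M_{\cE}f(z)=\sup_{t\in\cE}|f*\mu_t(z)|,\qquad p_c=\inf\{p>1: M_\cE \text{ is bounded on } L^p(\R^3)\}.
\]
Let $N(E,\delta)$ be the least number of intervals of length $\delta$ that cover $E\subset[1,2]$, and put
\[
E_l=2^{-l}\cE\cap[1,2],\qquad N(\cE,\delta)=\sup_{l\in\mathbb Z}N(E_l,\delta),\qquad \beta=\limsup_{\delta\to0}\frac{\log N(\cE,\delta)}{\log(1/\delta)}.
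\]
The known results fall into the following cases.

\noindent\textbf{Case (1)} $S$ is the unit sphere. Stein \cite{St} proved that $p_c=3/2$ for $\cE=(0,\infty)$. Seeger--Wainger--Wright \cite{SWW} proved that $p_c=1+\beta/2$ in general.

\noindent\textbf{Case (2)} $\cE=(0,\infty)$, $S$ is transversal, and $p>2$. Ikromov--Kempe--M\"uller \cite{IKM} found the sharp range in terms of the height of $S$.

\noindent\textbf{Case (3)} $\cE=(0,\infty)$, $S$ is transversal, and $p\le2$. Here the height no longer determines $p_c$. After the work \cite{BDIM1}, Buschenhenke--Ikromov--M\"uller \cite{BIM} formulated a \emph{geometric conjecture}, which says roughly that $p_c$ can be found by testing on characteristic functions of symmetric convex bodies. They proved it for analytic surfaces outside an exceptional class. A prototype of that class was settled in \cite{BDIM2}.

\noindent\textbf{Case (4)} $\cE=(0,\infty)$ and $S$ is not transversal. Zimmermann \cite{Z} studied analytic surfaces through the origin for $p>2$. Mixed homogeneous surfaces were treated recently by Buschenhenke--Li--M\"uller--Wang \cite{BLMW} and Li--Wang \cite{LW2}.

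\noindent\textbf{Case (5)} $\cE$ is general and the curvature may vanish. Li--Wang \cite{LW} proved $L^p$-improving estimates for plane curves of finite type with $\cE\subset[1,2]$. They pointed out that the analogue of \cite{SWW} for curves and surfaces of finite type was open.

Our theorem covers all of these cases for surfaces in $\R^3$. Define the testing constant
\begin{equation}\label{test}
T_p(\cE)=\sup_{l\in\mathbb Z}\ \sup_{B}\ |B|^{-1/p}\,\|M_{E_l}\chi_B\|_{L^p(\R^3)},
\end{equation}
where $B$ runs over the bounded open convex sets that are symmetric about the origin. By scaling, $T_p(\cE)$ is finite whenever $M_\cE$ is bounded on $L^p$.

\begin{theorem}\label{main}
Let $S\subset\R^3$ be a smooth surface of finite type, $\cE\subset(0,\infty)$ and $1<p<\infty$. Suppose that $T_p(\cE)<\infty$. Then $M_\cE$ is bounded on $L^{p_1}(\R^3)$ for every $p_1>p$. Consequently
\[
p_c=\inf\{p>1:\ T_p(\cE)<\infty\}.
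\]
The same bounds hold for $M_{\cE'}$ whenever $N(\cE',\delta)\lesssim N(\cE,\delta)$ for $0<\delta<1$.
\end{theorem}

\begin{remark}
For $\cE=(0,\infty)$ the theorem gives the geometric conjecture, in the testing form \eqref{test}, for every smooth surface of finite type in any position. For general $\cE$ it shows that, as for the sphere, only the covering numbers matter. The proof also gives an explicit list of tests; see \eqref{B1}, \eqref{B2} and Remark \ref{cone}. We do not treat the endpoint $p=p_c$, off-diagonal estimates or higher dimensions, and we do not express $p_c$ through Newton diagrams.
\end{remark}

The proof does not classify singularities. At frequency $\Lambda$ we cut the surface into $O(\Lambda^\epsilon)$ pieces, called cells. Each cell is a linear image of a thin ribbon around a twisted cubic, on which five determinants are essentially constant. Below a threshold frequency a cell behaves like a thickened space curve. Above it, the Fourier transform of the cell lives near its Gauss image. In both ranges the relevant frequencies form a chain of sectors along a cone, and on a single sector the trivial interpolation bound is controlled by a test in \eqref{test}.

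The main point is to add up the sectors without loss. Let $r=\max\{p,p'\}$. We apply decoupling in $L^{2r-2}$ with a positive majorant of the operator in the denominator. The majorant is again a maximal operator of the same kind. It enters with a power less than $1/2$, so it can be absorbed.

Several ingredients come from earlier work. Our weighted inequality is a form of the refined decoupling of Guth--Iosevich--Ou--Wang \cite{GIOW}; see also \cite{CIW}. The decomposition near the binormal cone follows Pramanik--Seeger \cite{PS} and Ko--Lee--Oh \cite{KLO2}. Polynomial approximation on small squares is used in related problems by Li--Yang \cite{LY} and Oh \cite{Oh}, and the use of Wronskians follows Dendrinos--Wright \cite{DW}. For a ribbon of zero width and $p\ge2$, Section \ref{low} amounts to the helical maximal theorem of \cite{KLO1,BGHS}, which Gan--Oh--Shin \cite{GOS} have extended to all dimensions.

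\textbf{Conventions}: We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Constants may depend on $S$, $\psi$, $p$, $\epsilon$ and on bounds for the complexity of semialgebraic sets. We use freely the standard properties of semialgebraic sets of bounded complexity \cite{BCR}: closure under first-order operations, cylindrical decomposition, piecewise monotonicity, semialgebraic choice, and the bounded multiplicity of local diffeomorphisms.

\section{Preliminaries}

Fix $p$ as in Theorem \ref{main}, and put
\[
r=\max\{p,p'\},\qquad a=2-2/r\in[1,2),\qquad \cN(\tau)=N(\cE,1/\tau).
\]
Then $\cN(\lambda\tau)\lesssim\lambda\,\cN(\tau)$ for $\lambda\ge1$. Let $E\subset[1,2]$ be any set with $N(E,1/\tau)\lesssim\cN(\tau)$. All estimates will be uniform in $E$.

Let $\omega_\Lambda(z)=\Lambda^3(1+\Lambda|z|)^{-4}$. For a symmetric convex body $B$ with gauge $\|\cdot\|_B$, let $\omega_B=|B|^{-1}(1+\|z\|_B)^{-N}$, where $N$ is large depending on $\epsilon$. For a positive measure $\nu$ and $\Lambda\ge1$, let $\cM(\nu,\Lambda)$ be the norm on $L^p$ of
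\[
f\mapsto\sup_{t\in E}\ \nu_t*\omega_\Lambda*|f|.
\]
Let $\phi_\lambda$ be a standard cutoff to $|\xi|\approx\lambda$, equal to $1$ for $\lambda/4\le|\xi|\le4\lambda$, and put $\nu^\lambda=\nu*\check\phi_\lambda$.

\begin{lemma}\label{basic}
(i) If $\nu'$ is obtained from $\nu$ by moving mass a distance at most $A/\Lambda$, with $A\ge1$, then $\cM(\nu',\Lambda)\lesssim A^4\cM(\nu,\Lambda)$.

(ii) If $\Lambda'\le\Lambda$, then $\cM(\nu,\Lambda')\lesssim\cM(\nu,\Lambda)\le(\Lambda/\Lambda')^3\cM(\nu,\Lambda')$.

(iii) If $\nu$ is supported in $\{|z|\le\tau\}$, then $E$ may be replaced by a $(\Lambda\tau)^{-1}$-net of $E$ at the cost of a constant. In particular $\cM(\nu,\Lambda)\lesssim\|\nu\|\,\cN(\Lambda\tau)^{1/p}$.

(iv) For finite $E'\subset E$, with the sum over dyadic $\lambda$,
\[
\Big\|\max_{t\in E'}\nu_t*\omega_\Lambda*|f|\Big\|_p\lesssim\Big(\cM(\nu,\Lambda^{1-\epsilon})+\sum_{\Lambda^{1-\epsilon}\le\lambda\le\Lambda}\ \sup_{\|g\|_p\le1}\Big\|\max_{t\in E'}|\nu^\lambda_t*g|\Big\|_p\Big)\|f\|_p .
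\]
\end{lemma}

\begin{proof}
Parts (i)--(iii) follow from Young's inequality and the pointwise bounds
\[
\omega_\Lambda(z+z')\le(1+\Lambda|z'|)^4\omega_\Lambda(z),\qquad \omega_{\Lambda'}\lesssim\omega_{\Lambda'}*\omega_\Lambda,\qquad \omega_\Lambda\le(\Lambda/\Lambda')^3\omega_{\Lambda'}.
\]
For (iv), note that $\omega_\Lambda$ is comparable to a function with Fourier support in $|\xi|\le\Lambda/2$, and apply a Littlewood--Paley decomposition to that function.
\end{proof}

Let $\bb(s)$ be a curve in $\R^3$, defined on a bounded interval, with bounded derivatives and $|\det(\bb,\bb',\bb'')|\approx1$. Divide the interval into intervals $I$ of length $\approx\sigma$ with centres $s_I$, and let $L$ be any invertible linear map. We call the boxes
\[
\Theta_I=L\big\{\zeta_0\bb(s_I)+\zeta_1\bb'(s_I)+\zeta_2\bb''(s_I):\ |\zeta_j|\le C\sigma^j\big\}
\]
a \emph{$\sigma$-family}. We write $\Theta_I^+$ for the part of $\Theta_I$ where $|\zeta_0|\ge1/C$, and $B_I$ for the polar body of $\Theta_I$.

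We use the decoupling theorem for the cone \cite[Theorem 1.2]{BD}, in its standard form for cones over curves with nonvanishing curvature (see \cite[Section 7]{BD} and \cite{PS}). If $g_J$ has Fourier support in $\Theta_J^+$ for a $K^{-1}$-family, then for $q\ge2$
\begin{equation}\label{dec}
\Big\|\sum_Jg_J\Big\|_q\le C_\epsilon K^{(\frac12-\frac3q)_++\epsilon}\Big(\sum_J\|g_J\|_q^2\Big)^{1/2}.
\end{equation}

\begin{proposition}\label{absorb}
Let $\{\Theta_I\}$ be a $\sigma$-family with $B_I\supset\{|z|\le c/\lambda\}$. Let $\psi_I$ be bump functions adapted to $\Theta_I$ and supported in $\Theta_I^+$. If $\sigma\approx1$, we allow bump functions adapted to any bounded number of boxes. Let $\nu_I$ be positive measures with $\|\nu_I\|\le A_1$ and $|\widehat{\nu_I}\psi_I|\le A_2$. Put
\[
\mathcal K=\sum_I\nu_I*\check\psi_I,\qquad W=\sum_I\nu_I*\omega_{B_I},\qquad \cA=\sigma^{-(1-\frac4r)_+}A_1^{1-\frac2r}A_2^{\frac2r}.
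\]
Then for every finite $E'\subset E$,
\[
\Big\|\max_{t\in E'}|\mathcal K_t*f|\Big\|_p\lesssim\sigma^{-\epsilon}\big(\cA\,(\#E')^{1/p}\big)^{\frac1a}\,\cM(W,\lambda)^{1-\frac1a}\,\|f\|_p .
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{factor}
|\mathcal K*f|\le u^{1/a}\,(W*|f|)^{1-1/a}\quad\text{for some $u$ with}\quad\|u\|_r\lesssim\sigma^{-\epsilon}\cA\,\|f\|_r .
\end{equation}
Let $q=2r-2=ar$, and let $K$ be a large constant. Put $g_I=\nu_I*\check\psi_I*f$ and $\varpi_I=\nu_I*\omega_{K^2B_I}*|f|$. Group the intervals $K$-adically. For an interval $U$ of this tree, let $g_U$ and $\varpi_U$ be the sums over $I\subset U$, and let
\[
\mathcal I(U)=\int|g_U|^q\varpi_U^{2-r}.
\]

Let $J$ run over the children of $U$. Change variables so that the box $\Theta_U$ is comparable to the unit cube. Then the functions $g_J$ have Fourier supports as in \eqref{dec}. Since $B_U\subset CB_I$ for $I\subset U$, we also have
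\begin{equation}\label{lc}
\varpi_J(z+z')\le C(1+|z'|/K^2)^N\varpi_J(z).
\end{equation}
All of these constants are independent of $K$.

Let $\varphi$ be a Schwartz function with $|\varphi|\ge1$ on the unit ball and with Fourier support in the unit ball. Put $\varphi_z=\varphi((\cdot-z)/K^2)$. Apply \eqref{dec} to the functions $g_J\varphi_z$, and then H\"older's inequality in the form
\[
\Big(\sum_J y_J^2\Big)^{q/2}\le\Big(\sum_J\varpi_J(z)\Big)^{r-2}\sum_Jy_J^q\,\varpi_J(z)^{2-r}.
\]
This gives
\[
\varpi_U(z)^{2-r}\|g_U\varphi_z\|_q^q\le C_\epsilon K^{(r-4)_++\epsilon}\sum_J\varpi_J(z)^{2-r}\|g_J\varphi_z\|_q^q .
\]
Integrating in $z$ and using \eqref{lc}, we get $\mathcal I(U)\le C_\epsilon K^{(r-4)_++\epsilon}\sum_J\mathcal I(J)$.

We iterate this with $K$ so large that $C_\epsilon\le K^\epsilon$. The last incomplete step, and the case $\sigma\approx1$, need only H\"older's inequality. Since $|g_I|\lesssim\varpi_I\approx\nu_I*\omega_{B_I}*|f|$, we obtain
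\[
\int|\mathcal K*f|^q\,(W*|f|)^{2-r}\lesssim\sigma^{-(r-4)_+-2\epsilon}\sum_I\|g_I\|_r^r .
\]
The supports of the $\psi_I$ have bounded overlap. Hence interpolation between $r=2$ and $r=\infty$ gives $\sum_I\|g_I\|_r^r\lesssim A_1^{r-2}A_2^2\|f\|_r^r$. This proves \eqref{factor}. The same inequality holds for the dilates and the adjoints of $\mathcal K$ and $W$.

Since $W\lesssim W*\omega_\lambda$, the operator $f\mapsto\max_{t\in E'}W_t*|f|$ has norm $O(\cM(W,\lambda))$ on $L^p$. If $p\ge2$, we apply \eqref{factor} for each $t$, use $\|\max_tu_t\|_p^p\le\sum_t\|u_t\|_p^p$, and conclude by H\"older's inequality.

If $p<2$, by duality we must bound $\|\sum_t\mathcal K_t^**g_t\|_r$ when $\|\sum_t|g_t|\|_r\le1$. By \eqref{factor} and H\"older's inequality,
\[
\Big|\sum_t\mathcal K_t^**g_t\Big|\le\Big(\sum_tu_t\Big)^{1/a}\Big(\sum_tW_t^**|g_t|\Big)^{1-1/a}.
\]
Here $\|\sum_tu_t\|_r\lesssim\sigma^{-\epsilon}\cA\sum_t\|g_t\|_r\le\sigma^{-\epsilon}\cA(\#E')^{1/p}$. The second sum has $L^r$ norm $O(\cM(W,\lambda))$ by duality.
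\end{proof}

\section{Cells: Proof of Theorem \ref{main}}

Fix absolute constants $0<\epsilon_0\ll c_0\ll1$. Let $\mathbb D$ be the unit bidisc in $\mathbb C^2$, with coordinates $(x,y)$, and let $Q=(-c_0,c_0)^2$. A holomorphic function $F$ on $\mathbb D$ is \emph{stable} if $|F-F(0)|\le\epsilon_0|F(0)|$. This allows $F\equiv0$.

A \emph{cell} is a holomorphic map $\Phi:\mathbb D\to\mathbb C^3$ whose restriction to the real points is a real semialgebraic immersion, and which has the following two properties.

\textbf{(C1)} For some $v\in\R^3$ we have $\Phi=v+(x,x^2/2,x^3/6)+(0,O(\epsilon_0),O(\epsilon_0))$. The error bound also holds for derivatives up to order four.

It follows that $\Phi_y=c_2\Phi_{xx}+c_3\Phi_{xxx}$ with holomorphic $c_2,c_3$. Put
\[
w=|c_2(0)|+|c_3(0)|,\qquad \bb=\Phi_x\times\Phi_{xx},\qquad \bN=\Phi_x\times\Phi_y .
\]

\textbf{(C2)} We have $|c_2-c_2(0)|\le\epsilon_0w$, and the following five functions are stable:
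\[
c_3,\quad \bb\cdot\Phi,\quad \bN\cdot\Phi,\quad \det(\bN,\bN_x,\bN_y),\quad \det(\bN,\bN_x,\bN_{xx}).
\]

For $X\subset Q$, let $\mu_\Phi^X$ be the image under $\Phi$ of Lebesgue measure on $X$. We attach to the cell the following numbers, all evaluated at the origin:
\begin{gather*}
\tau_0=1+|v|,\qquad k=\frac{|c_3|}{w}+w^{1/2},\qquad \Lambda_0=\frac1{wk},\\
h=\frac{|\bN\cdot\Phi|}{w},\qquad \vartheta_0=\frac{|\det(\bN,\bN_x,\bN_y)|}{w^3},\qquad \kappa=\frac{|\det(\bN,\bN_x,\bN_{xx})|}{w^3}.
\end{gather*}
Thus $w$ is the width of the ribbon and $h$ measures the distance from its tangent planes to the origin. The numbers $\vartheta_0$ and $\kappa$ are the thickness and the curvature of its Gauss image.

By (C1), $\bb\cdot\Phi=v_3-v_2x+v_1x^2/2+x^3/6+O(\epsilon_0\tau_0)$, and this function is stable. Hence
\begin{equation}\label{facts}
|\bb\cdot\Phi|\approx\tau_0,\qquad 0<w\lesssim\epsilon_0,\qquad |c_3|\lesssim\Lambda_0^{-1},\qquad k^{-3}\le\Lambda_0\le w^{-3/2}.
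\end{equation}
Put $\gamma(x)=\Phi(x,0)$ and $Y_j=\int_0^yc_j$. Integrating $\Phi_y$ gives, on $\frac12\mathbb D$,
\begin{equation}\label{expand}
\Phi=\gamma+Y_2\gamma''+Y_3\gamma'''+O(w^2)=\gamma+Y_2\gamma''+O(\Lambda_0^{-1}).
\end{equation}

We now define two quantities that govern the cell. Put $\sigma_\lambda=\min\{1,(\lambda w)^{-1}\}$, which is at least $\lambda^{-1/3}$ when $1\le\lambda\le\Lambda_0$. Let
\begin{equation}\label{B1}
\cB_1(\Lambda)=\sup\Big\{\sigma^{\min\{1-\frac3r,\frac1r\}}\lambda^{-\frac1r}\cN(\lambda\tau_0)^{\frac1p}:\ 1\le\lambda\le\min\{\Lambda,\Lambda_0\},\ \lambda^{-\frac13}\le\sigma\le\sigma_\lambda\Big\}.
\end{equation}
Note that $\cB_1(\Lambda)\ge\cN(\tau_0)^{1/p}$. Next let $R_0$ be a large absolute constant. For $R\ge R_0$ and $\lambda\ge R\Lambda_0$, put
\begin{equation}\label{param}
\vartheta=\vartheta_0+\frac{Rk}{\lambda w},\qquad \sigma=\min\{1,(\vartheta/\kappa)^{1/2}\},\qquad m=\frac1{\lambda(w\vartheta)^{1/2}},\qquad \tau=\lambda h+\frac{\tau_0}w,
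\end{equation}
and let
\begin{equation}\label{B2}
\cB_2(\Lambda)=\sup\Big\{m^{\frac2r}\sigma^{\min\{1-\frac2r,\frac2r\}}\cN(\tau)^{\frac1p}:\ R\ge R_0,\ R\Lambda_0\le\lambda\le\Lambda\Big\}.
\end{equation}
An empty supremum is $0$. Finally, let $T(\nu,\Lambda)$ be the constant \eqref{test} for the measure $\nu$, with $B$ restricted to sets that contain $\{|z|\le1/\Lambda\}$.

Theorem \ref{main} follows from the next four lemmas. In the last three, the constants depend on the cell only through its complexity.

\begin{lemma}\label{cells}
Let $\Psi$ parametrize the graph of a non-affine polynomial of two variables. Let $X\subset[0,1]^2$ be semialgebraic, and $\nu=\Psi_*(\chi_Xdu)$. Suppose that the degree of $\Psi$ and the complexity of $X$ are bounded. For $\epsilon>0$ and small $\delta$ there are $O(\delta^{-\epsilon})$ cells $\Phi$ of bounded complexity, invertible linear maps $L_\Phi$ and numbers $c_\Phi>0$ such that
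\[
c_\Phi(L_\Phi)_*\mu_\Phi^Q\lesssim\nu\ \text{ for each }\Phi,\qquad \nu\lesssim\sum_\Phi c_\Phi(L_\Phi)_*\mu_\Phi^{Q/2}+\nu',\qquad\|\nu'\|\lesssim\delta^2.
\]
\end{lemma}

\begin{lemma}\label{lowlemma}
For $1\le\Lambda\le\Lambda_0$ we have $\cM(\mu_\Phi^Q,\Lambda)\lesssim\Lambda^\epsilon\cB_1(\Lambda)$.
\end{lemma}

\begin{lemma}\label{highlemma}
For all $\Lambda\ge1$ we have $\cM(\mu_\Phi^{Q/2},\Lambda)\lesssim\Lambda^\epsilon\big(\cB_1(\Lambda)+\cB_2(\Lambda)\big)$.
\end{lemma}

\begin{lemma}\label{testlemma}
For all $\Lambda\ge1$ we have $\cB_1(\Lambda)+\cB_2(\Lambda)\lesssim T(\mu_\Phi^Q,\Lambda)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By a partition of unity and a rotation, we may assume that $\mu$ is the image of $\psi(u)du$ under a graph map. By the finite type assumption there is an integer $d\ge2$ such that the $s$-neighbourhood of any plane has $\mu$-measure $O(s^{1/d})$. We first prove that
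\begin{equation}\label{eps}
\cM(\mu,\Lambda)\lesssim\Lambda^{\epsilon}\qquad\text{for every }\epsilon>0.
\end{equation}

Let $\delta=1/\Lambda$ be small. Cut the parameter domain into squares of side $\delta^\epsilon$. On each square, replace the graph map and $\psi$ by Taylor polynomials $\Psi$ and $\tilde\psi$ of bounded degree, with errors at most $\delta^{2d+2}$. The graph of $\Psi$ is not a plane. Apply Lemma \ref{cells} to the sets where $2^{-j}\le\tilde\psi<2^{1-j}$, for $2^{-j}\ge\delta^2$.

By Lemma \ref{basic}(iii), a piece of mass $O(\delta^2)$ contributes $O(\delta)$. So it suffices to treat one of $O(\delta^{-C\epsilon})$ measures $cL_*\mu_\Phi^{Q/2}$ with $c\ge\delta^2$. Here $cL_*\mu_\Phi^Q$ is dominated by $C\mu$ after its mass is moved by at most $\delta^{2d+2}$.

The cell affinely spans a box of unit size, so $\|L\|\lesssim1$. Its image lies within $O(\|L^{-1}\|^{-1})$ of a plane. Hence $\delta^2\lesssim(\|L^{-1}\|^{-1}+\delta^{2d+2})^{1/d}$, which gives $\|L^{-1}\|\lesssim\delta^{-2d}$.

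The first bound gives $\omega_\Lambda\lesssim\omega_\Lambda*L_*\omega_\Lambda$. The second shows that $LB$ contains a ball of radius $\delta^{2d+2}$ whenever $B$ contains one of radius $\delta$. Lemmas \ref{highlemma} and \ref{testlemma} therefore yield
\[
c\,\cM(L_*\mu_\Phi^{Q/2},\Lambda)\lesssim c\,\cM(\mu_\Phi^{Q/2},\Lambda)\lesssim\Lambda^\epsilon c\,T(\mu_\Phi^Q,\Lambda)\lesssim\Lambda^\epsilon T_p(\cE).
\]
This proves \eqref{eps}.

Next we use Oh's local smoothing theorem \cite[Theorem 1.3]{Oh}. For a smooth graph of finite type and all sufficiently large $P$, it says that $f\mapsto\chi(t)f*\mu_t$ maps $L^P(\R^3)$ to the Sobolev space $L^P_\alpha(\R^4)$ for every $\alpha<2/P$, where $\chi\in C_c^\infty((1/2,4))$. Let $\Delta_\lambda$ be the Littlewood--Paley projections. By Sobolev embedding in $t$, the operator $\sup_{1\le t\le2}|\mu_t*\Delta_\lambda f|$ has norm $O(\lambda^{-1/(2P)})$ on $L^P$. Interpolating with \eqref{eps}, we find for each $p<p_1<\infty$ a number $c>0$ with
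\begin{equation}\label{decay}
\Big\|\sup_{t\in E}|\mu_t*\Delta_\lambda f|\Big\|_{p_1}\lesssim\lambda^{-c}\|f\|_{p_1}.
\end{equation}

Let $\cE'$ be as in the theorem, and define
\[
M_l^\lambda f=\sup_{t\in\cE'\cap[2^l,2^{l+1}]}|\mu_t*\Delta_{2^{-l}\lambda}f|.
\]
Then $M_{\cE'}f$ is bounded by a multiple of the Hardy--Littlewood maximal function plus $\sum_{\lambda\ge1}\sup_lM_l^\lambda f$. By \eqref{decay} and scaling, the map $(f_l)\mapsto(M^\lambda_lf_l)$ has norm $O(\lambda^{-c})$ on $L^{p_1}(\ell^{p_1})$. For $p_1\ge2$ the theorem now follows from Littlewood--Paley theory.

For $p_1<2$ we use the argument of \cite{NSW}. Restrict $l$ to a finite set, and let $A<\infty$ be the norm of the corresponding maximal operator on $L^{p_1}$. By positivity, the map above has norm $O(A)$ on $L^{p_1}(\ell^\infty)$. By interpolation it has norm $O(\lambda^{-cp_1/2}A^{1-p_1/2})$ on $L^{p_1}(\ell^2)$. Littlewood--Paley theory gives $A\lesssim1+A^{1-p_1/2}$, so $A\lesssim1$.
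\end{proof}

\begin{remark}\label{cone}
As an example, let $S$ be a transversal piece of a circular cone, away from the vertex. Up to linear maps, the support of $\mu$ is covered by finitely many cells with $w,k,\kappa,h\approx1$ and $\vartheta_0=0$. Then $\cB_1\approx1$, and $\cB_1+\cB_2$ is comparable to $\sup_{\lambda\le\Lambda}\lambda^{-\min\{1/2,2/r\}}\cN(\lambda)^{1/p}$. Hence $p_c=\max\{2\beta,1+\beta/2\}$ if $\mu\ne0$.
\end{remark}

\section{The case when $\Lambda\le\Lambda_0$: Proof of Lemma \ref{lowlemma}}\label{low}

Fix $0\le\varphi\in C_c^\infty(\R)$ with $\varphi\ge1$ on $[-1,1]$. For a curve $\gamma$, let $\rho_\gamma$ be the image of $\varphi(y)\,dx\,dy$, $|x|\le c_0$, under $(x,y)\mapsto\gamma(x)+yw\gamma''(x)$. By \eqref{expand} and Lemma \ref{basic}(i),
\[
\cM(\mu_\Phi^Q,\Lambda)\lesssim\cM(\rho_\gamma,\Lambda),\qquad\gamma=\Phi(\cdot,0).
\]
Indeed, if $|c_2(0)|\ge w/2$ we change variables from $y$ to $Y_2/w$. Otherwise $w\lesssim1/\Lambda_0$, and both measures lie within $O(1/\Lambda)$ of the curve.

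Call a family of curves \emph{admissible} if the following hold uniformly: the curves are semialgebraic of bounded complexity, $|\gamma|\lesssim\tau_0$, each derivative of $\gamma$ is bounded, and $G=(\gamma',\gamma'',\gamma''')$ has determinant bounded away from $0$. Let $\alpha$ be the infimum of the exponents $\alpha'\ge0$ such that
\[
\cM(\rho_\gamma,\Lambda)\lesssim\Lambda^{\alpha'}\cB_1(\Lambda),\qquad 1\le\Lambda\le\Lambda_0\le w^{-3/2},
\]
holds on every admissible family, with a constant independent of $w,\tau_0,\Lambda_0$. Lemma \ref{basic}(iii) gives $\alpha\le1$. We show that $\alpha=0$.

Let $\epsilon$ be small and $\Lambda$ large. Replace $E$ by a $(\Lambda\tau_0)^{-1}$-net $E'$, apply Lemma \ref{basic}(iv), and fix $\lambda\in[\Lambda^{1-\epsilon},\Lambda]$. Then $\#E'\lesssim\Lambda^\epsilon\cN(\lambda\tau_0)$.

\subsection{Decomposition near the binormal cone}

Write $P=\xi\cdot\gamma$. Choose a large constant $C_1$ and then a larger integer $K_0$. Divide $[-c_0,c_0]$ $K_0$-adically into intervals $J$, with centres $x_J$ and lengths $\sigma$, stopping when $\sigma\approx\lambda^{-1/3}$. Let $\rho_J$ be the part of $\rho_\gamma$ with $x\in J$.

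Let $\eta$ be a bump function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\eta_J=1$ for the top interval, and otherwise
\[
\eta_J(\xi)=\eta\Big(\frac{P'(x_J)}{C_1\lambda\sigma^2}\Big)\,\eta\Big(\frac{P''(x_J)}{C_1\lambda\sigma}\Big).
\]
Let $\hat J$ be the parent of $J$. For $|\xi|\approx\lambda$, Taylor's formula shows that $\eta_{\hat J}=1$ on the support of $\eta_J$. Telescoping gives
\[
\rho_\gamma^\lambda=\sum_J\rho_J*\check\psi_J,
\]
where the sum is over all intervals below the top one. Here $\psi_J=\phi_\lambda(\eta_{\hat J}-\eta_J)$, except that $\psi_J=\phi_\lambda\eta_{\hat J}$ for the shortest intervals.

For fixed $\sigma$, the $\psi_J$ are adapted to a $\sigma$-family along the curve $\gamma'\times\gamma''$. For every $x\in J$, the polar body $B_J$ is comparable to the image of the unit ball under $G(x)D_\sigma$, where $D_\sigma=\lambda^{-1}\operatorname{diag}(\sigma^{-2},\sigma^{-1},1)$.

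We claim that on the support of $\psi_J$,
\begin{equation}\label{vdc}
|\widehat{\rho_J}(\xi)|=\Big|\int_Je^{-iP}\widehat\varphi(wP'')\,dx\Big|\lesssim(\lambda\sigma)^{-1/2}\min\{1,\sigma_\lambda/\sigma\}^{3/2}.
\end{equation}
This is trivial for the shortest intervals. For the others, $\eta_J(\xi)\ne1$, so Taylor's formula gives $|P'|+\sigma|P''|\gtrsim\lambda\sigma^2$ on $J$. Split $J$ into $O(1)$ intervals on which $P'$ and $P''$ are monotone and one of the two terms dominates. Van der Corput's lemma bounds the integral by a constant times
\[
(\lambda\sigma^2)^{-1}+(\lambda\sigma)^{-1/2}(1+w\lambda\sigma)^{-2}.
\]
This implies \eqref{vdc}, because $\lambda\sigma^3\gtrsim1$ and $\lambda\sigma_\lambda^3\ge1$.

We apply Proposition \ref{absorb} to each of the $O(\log\lambda)$ values of $\sigma$, with $A_1\approx\sigma$ and $A_2$ given by \eqref{vdc}. We get
\[
\cA\lesssim\sigma^{\min\{1-\frac3r,\frac1r\}}\lambda^{-\frac1r}\min\{1,\sigma_\lambda/\sigma\}^{\frac3r}\le\min\{\sigma,\sigma_\lambda\}^{\min\{1-\frac3r,\frac1r\}}\lambda^{-\frac1r}.
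\]
Therefore $\cA(\#E')^{1/p}\lesssim\Lambda^\epsilon\cB_1(\Lambda)$.

\subsection{The majorant}

The measure $W$ is comparable to the image of $\varphi(y)(1+|Z|)^{-N}dx\,dy\,dZ$, with $Z\in\R^3$, under
\[
(x,y,Z)\mapsto\gamma_Z(x)+yw\gamma''(x),\qquad\gamma_Z=\gamma+GD_\sigma Z.
\]
Let $R=\Lambda^\epsilon$. Since $\|D_\sigma\|\lesssim\lambda^{-1/3}$, the curves $\gamma_Z$ with $|Z|\le R$ form an admissible family. They also satisfy
\[
w|\gamma_Z''-\gamma''|\lesssim Rw\lambda^{-1/3}\le R/\lambda .
\]
By Lemma \ref{basic}(i), this part of $W$ contributes $O(R^4\Lambda^{\alpha+\epsilon}\cB_1(\Lambda))$ to $\cM(W,\lambda)$.

The part with $|Z|\approx2^j>R$ has mass $O(2^{-j(N-3)})$ and lies in a ball of radius $O(2^j\tau_0)$. By Lemma \ref{basic}(iii), these parts together contribute $O(R^{4-N}\lambda\,\cN(\tau_0)^{1/p})$. This is $O(\cB_1(\Lambda))$ when $N$ is large. Thus $\cM(W,\lambda)\lesssim\Lambda^{\alpha+5\epsilon}\cB_1(\Lambda)$.

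Lemma \ref{basic}(iv) and Proposition \ref{absorb} now give
\begin{equation}\label{boot}
\alpha\le\max\big\{(1-\epsilon)\alpha,\ (1-1/a)\alpha+C\epsilon\big\}
\end{equation}
for every small $\epsilon$. Since $1-1/a<1/2$, it follows that $\alpha=0$. \hfill$\Box$

\section{The case when $\Lambda>\Lambda_0$: Proof of Lemma \ref{highlemma}}

\subsection{Gauss coordinates}

By (C1) and (C2), the vector $\bN/w=(c_2\bb+c_3\bb_x)/w$ lies within $O(\epsilon_0)$ of
\[
\hat c_2\,(x^2/2,-x,1)+\hat c_3\,(x,-1,0),\qquad|\hat c_2|+|\hat c_3|=1 .
\]
This vector and its $x$-derivative are uniformly linearly independent. After a rotation of $\R^3$, we may therefore assume that $\bN$ is parallel to
\[
\bn=(s,H(s,y),1),
\]
where $(s,y)$ are holomorphic coordinates on a fixed complex neighbourhood of $\overline Q$.

Suppose that $k$ is small. Then $\bn$ is parallel to $\bb+(c_3/c_2)\bb_x$, where $c_3/c_2=O(k)$ and $\bb_y=O(w)=O(k^2)$. It follows that
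\[
\kappa\approx1,\qquad \vartheta_0\lesssim k^2,\qquad \partial s/\partial y=O(k).
\]
The last two bounds are trivial when $k\approx1$.

In the rest of this subsection, derivatives refer to the coordinates $(s,y)$. Since $\bN\cdot\Phi_{xx}=O(|c_3|)$, we have on the complex neighbourhood
\begin{equation}\label{gauss}
\begin{gathered}
|\Phi_s|\lesssim1,\qquad|\Phi_y|\lesssim k,\qquad|\bn\cdot\Phi_{ss}|\lesssim k,\qquad\Big|\frac{\partial(\Phi_1,\Phi_2)}{\partial(s,y)}\Big|\approx w,\\
|H_y|\approx\vartheta_0,\qquad|H_{ss}|\approx\kappa,\qquad|\bn\cdot\Phi|\approx h .
\end{gathered}
\end{equation}
Since $\lambda\ge R\Lambda_0$, the parameters \eqref{param} satisfy
\begin{equation}\label{rel}
\vartheta^{1/2}\lesssim\sigma\lesssim k,\qquad\kappa\sigma^2\le\vartheta,\qquad\frac{k}{\lambda w\vartheta}\le\frac1R .
\end{equation}

Let $\Gamma(s)=H(s,0)$. Divide the range of $s$ into intervals $I$ of length $\approx\sigma$ with centres $s_I$. If $\sigma\approx1$ we use a single interval. Put
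\[
\ell_1(\xi)=\xi_1-s_I\xi_3,\qquad\ell_2(\xi)=\xi_2-\Gamma(s_I)\xi_3-\Gamma'(s_I)\ell_1(\xi).
\]
Let $Z_1=z_1+\Gamma'(s_I)z_2$, $Z_2=z_2$ and $Z_3=\bn(s_I,0)\cdot z$, so that $\xi\cdot z=\ell_1Z_1+\ell_2Z_2+\xi_3Z_3$. Define
\begin{align*}
\Theta_I&=\{|\ell_1|\le\lambda\sigma,\ |\ell_2|\le\lambda\vartheta,\ |\xi_3|\le\lambda\},\\
B_I&=\{|Z_1|\le(\lambda\sigma)^{-1},\ |Z_2|\le(\lambda\vartheta)^{-1},\ |Z_3|\le\lambda^{-1}\}.
\end{align*}
Up to constants, $B_I$ is the polar body of $\Theta_I$. If $\sigma<1$ then $\vartheta=\kappa\sigma^2$, and these boxes form a $\sigma$-family.

We use $Z_1,Z_2$ as local coordinates on the surface, and put
\[
X_1=(\lambda\sigma)^{-1}\partial_{Z_1},\qquad X_2=(\lambda\vartheta)^{-1}\partial_{Z_2}.
\]

\begin{lemma}\label{fields}
On the complex region $|s-s_I|\lesssim\sigma$, the vector fields $X_1,X_2$ are combinations of $\sigma\partial_s$ and $\partial_y$ with holomorphic coefficients of size $O(1/R)$. Moreover
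\[
X_1Z_3=-\frac{\ell_1(\bn)}{\lambda\sigma}=O(1/\lambda),\qquad X_2Z_3=-\frac{\ell_2(\bn)}{\lambda\vartheta}=O(1/\lambda).
\]
\end{lemma}

\begin{proof}
The last statement follows from $\bn\cdot d\Phi=0$, together with $\ell_1(\bn)=O(\sigma)$ and $\ell_2(\bn)=O(\vartheta_0+\kappa\sigma^2)=O(\vartheta)$.

For the first, note that $H_s-\Gamma'(s_I)=O(\vartheta_0+\kappa\sigma)=O(\vartheta/\sigma)$. Hence $\bn_s\cdot z=Z_1+O(\vartheta/\sigma)Z_2$. We also have
\[
\bn_s\cdot\Phi_s=-\bn\cdot\Phi_{ss}=O(k),\qquad\bn_s\cdot\Phi_y=\bn_y\cdot\Phi_s=O(\vartheta_0).
\]
With \eqref{gauss} and \eqref{rel}, this gives
\[
\partial_sZ_1=O(k),\qquad\partial_yZ_1=O(k\vartheta/\sigma),\qquad\partial_sZ_2=O(1),\qquad\partial_yZ_2=O(k).
\]
The determinant of this matrix has size $w$. After inverting it, the four coefficients are bounded by constant multiples of $k/(\lambda w\sigma^2)$, $1/(\lambda w\sigma)$ and $k/(\lambda w\vartheta)$. Each of these is $O(1/R)$ by \eqref{rel}.
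\end{proof}

Let $\chi\in C_c^\infty(Q)$ be nonnegative, and let $\nu$ be the image of $\chi\,dx\,dy$ under $\Phi$. Write $\nu=\sum_I\mu_I$, using a smooth partition of unity in $s$. Lemma \ref{fields} has two consequences.

\textbf{(a)} Let $z\in AB_I$ with $1\le A\le R^{1/2}$. Flowing along a combination of $X_1$ and $X_2$ gives a map $u\mapsto u^z$, defined for $|s-s_I|\lesssim\sigma$, with
\[
\Phi(u)+z=\Phi(u^z)+O(A/\lambda).
\]
This map moves $s/\sigma$ and $y$ by $O(A/R)$. It preserves $dZ_1dZ_2$, so its Jacobian is $\approx1$.

\textbf{(b)} Let $|\xi|\approx\lambda$ and $\xi\notin C\Theta_I$. We have
\[
X_1(\xi\cdot\Phi)=\frac{\ell_1(\xi)-\xi_3\ell_1(\bn)}{\lambda\sigma},\qquad X_2(\xi\cdot\Phi)=\frac{\ell_2(\xi)-\xi_3\ell_2(\bn)}{\lambda\vartheta}.
\]
So one of these functions is comparable to a constant of size at least $1$ on the complex region. Each integration by parts along the corresponding field gains a factor $1/R$. Hence $\widehat{\mu_I}(\xi)=O(R^{-n})$ for every $n$. The same holds for the derivatives of $e^{iv\cdot\xi}\widehat{\mu_I}(\xi)$.

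\subsection{The size of the multiplier}

\begin{lemma}\label{mult}
If $R\ge\lambda^\epsilon$ and $|\xi|\approx\lambda\ge R\Lambda_0$, then
\[
|\widehat\nu(\xi)|\lesssim\min\{(\lambda k)^{-1/2},\ \lambda^{-1}(w\vartheta_0)^{-1/2}\}\lesssim R^{1/2}m .
\]
\end{lemma}

\begin{proof}
We return to the coordinates $(x,y)$ and write $P=\xi\cdot\Phi$. Let $\sigma_0=(wk)^{1/3}$, so that $w^{1/2}\le\sigma_0\le k$. Cut $\nu$ smoothly into pieces with $|x-x_0|\le\sigma_0$.

Put $x=x_0+\sigma_0\tilde x$, and let $L$ have columns $\sigma_0^j\gamma^{(j)}(x_0)$, $j=1,2,3$. By \eqref{expand}, the map $\tilde\Phi=L^{-1}(\Phi-\gamma(x_0))$ is a small holomorphic perturbation of
\[
\big(\tilde x,\ \tilde x^2/2+\tilde c_2y,\ \tilde x^3/6+\tilde c_2\tilde xy+\tilde c_3y\big),\qquad\tilde c_j=c_j(0)/\sigma_0^j,\qquad|\tilde c_2|+|\tilde c_3|\approx1 .
\]
The second fundamental form of this model is proportional to the matrix with rows $(-\tilde c_3,\tilde c_2^2)$ and $(\tilde c_2^2,0)$. So $\tilde\Phi$ is a uniformly smooth surface with a principal curvature of size $1$.

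We use the identity $\det(\bN\cdot\nabla^2\Phi)=\det(\bN,\bN_x,\bN_y)$, whose right side has size $w^3\vartheta_0$. It shows that the Gaussian curvature of $\tilde\Phi$ has size
\[
\mathsf K=\sigma_0^{-8}w^3\vartheta_0=w\vartheta_0/(k\sigma_0)^2
\]
throughout the piece. Put $\tilde\xi=L^{\mathsf T}\xi$, so that $|\tilde\xi|\gtrsim\lambda\sigma_0^3\ge R$.

Locally write $\tilde\Phi$ as a graph $\phi(u_1,u_2)$ with $|\phi_{11}|\approx1$. Stationary phase in $u_1$ leaves a phase whose second derivative in $u_2$ has size $|\tilde\xi|\mathsf K$. By van der Corput's lemma, the piece contributes
\begin{equation}\label{piece}
O\big(\sigma_0|\tilde\xi|^{-1/2}(1+|\tilde\xi|\mathsf K)^{-1/2}\big).
\end{equation}
If $|\tilde\xi|\gtrsim\lambda k\sigma_0^2$, this is the claimed bound. It remains to show that, apart from $O(1)$ pieces with this property, every piece contributes $O(R^{-n})$ for all $n$.

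First suppose that $|\tilde\xi_1|\gg|\tilde\xi_2|+|\tilde\xi_3|$. Then we integrate by parts in $\tilde x$. If this inequality fails, Rouch\'e's theorem gives a complex zero of $\xi\cdot\gamma'$ within $O(\sigma_0)$ of $x_0$. Since $\xi\cdot\gamma'$ is a small perturbation of a quadratic polynomial, this happens for only $O(1)$ pieces.

Next suppose that $|\tilde\xi|\ll\lambda k\sigma_0^2$. Then $k\gg\sigma_0$, so $|c_3|\approx wk$. On a complex neighbourhood of the piece we have $|P_x|+|P_{xx}|\ll\lambda k$, and hence $|P_{xxx}|\approx\lambda$. It follows that
\[
|P_y|=|c_2P_{xx}+c_3P_{xxx}|\approx\lambda wk\ge R
\]
there, and we integrate by parts in $y$.
\end{proof}

\subsection{Completion of the proof}

Write $\cB=\cB_1(\Lambda)+\cB_2(\Lambda)$. Let $\alpha$ be the infimum of the exponents $\alpha'\ge0$ such that $\cM(\mu_\Phi^X,\Lambda)\lesssim\Lambda^{\alpha'}\cB$ for every compact $X\subset Q$. The constant may depend on $X$ and on the complexity. Again $\alpha\le1$.

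If $\Lambda^{1-2\epsilon}\le\Lambda_0$, then Lemmas \ref{basic}(ii) and \ref{lowlemma} give $\cM(\mu_\Phi^X,\Lambda)\lesssim\Lambda^{7\epsilon}\cB$. So assume that $\Lambda$ is large and $\Lambda^{1-2\epsilon}>\Lambda_0$. Put $R=\Lambda^\epsilon$, and choose $\chi=1$ near $X$.

We first discretize the dilations. For $u\in X$ and $t\in[1,2]$, define $u(t')$ by requiring that the first two coordinates of $t'\Phi(u(t'))$ agree with those of $t\Phi(u)$, with $u(t)=u$. By \eqref{gauss}, $|\dot u|\lesssim\tau_0/w$, and the map $u\mapsto u(t')$ has Jacobian $\approx1$. The third coordinate of $t'\Phi(u(t'))$ has derivative $\bn\cdot\Phi=O(h)$. Therefore
\[
(\mu_\Phi^X)_t*\omega_\Lambda\lesssim\nu_{t'}*\omega_\Lambda\qquad\text{if }|t-t'|\le c\,(\Lambda h+\tau_0/w)^{-1}.
\]
So we may replace $\mu_\Phi^X$ by $\nu$, and $E$ by a net $E'$ with this spacing.

Apply Lemma \ref{basic}(iv) and fix $\lambda\in[\Lambda^{1-\epsilon},\Lambda]$. Then $\lambda\ge R\Lambda_0$ and $\#E'\lesssim\Lambda^\epsilon\cN(\tau)$. If $\sigma$ is small, put
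\[
\psi_I(\xi)=\phi_\lambda(\xi)\,\eta_1\Big(\frac{\xi_1/\xi_3-s_I}{\sigma}\Big)\,\eta\Big(\frac{\xi_2/\xi_3-\Gamma(\xi_1/\xi_3)}{C\vartheta}\Big),
\]
where the functions $\eta_1((\cdot-s_I)/\sigma)$ form a partition of unity on a neighbourhood of the range of $s$. If $\sigma\approx1$, we take a single function, the product of $\phi_\lambda$ with a bump equal to $1$ on $C\Theta_I$.

Let $\nu_I$ be the sum of those $\mu_{I'}$ with $|s_{I'}-s_I|\le C'\sigma$, where $C'$ is large. By (b),
\[
\nu^\lambda=\sum_I\nu_I*\check\psi_I+O\big(\lambda^{-n}\omega_1(\cdot-v)\big)
\]
for every $n$. The error term contributes $O(\cN(\tau_0)^{1/p})=O(\cB)$. By (b) and Lemma \ref{mult}, we have $|\widehat{\nu_I}\psi_I|\lesssim R^{1/2}m$. Since $\|\nu_I\|\lesssim\sigma$, Proposition \ref{absorb} applies with
\[
\cA\lesssim R^{1/2}m^{\frac2r}\sigma^{\min\{1-\frac2r,\frac2r\}},\qquad\text{so that}\qquad\cA(\#E')^{1/p}\lesssim\Lambda^{2\epsilon}\cB .
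\]

It remains to bound the majorant $W=\sum_I\nu_I*\omega_{B_I}$. Consider the part of $\omega_{B_I}$ on $R^{1/2}B_I$. By (a), the corresponding part of $W$ is an average of measures, each obtained from a measure at most $C\mu_\Phi^{X'}$ by moving mass a distance $O(R^{1/2}/\lambda)$. Here $X'\subset Q$ is a fixed compact neighbourhood of the support of $\chi$. The remaining part of $W$ contributes $O(\cB)$, exactly as in Section \ref{low}. Hence $\cM(W,\lambda)\lesssim\Lambda^{\alpha+3\epsilon}\cB$.

We conclude that $\alpha\le7\epsilon$ or that \eqref{boot} holds. Since $\epsilon$ is arbitrary, $\alpha=0$. \hfill$\Box$

\section{Test functions: Proof of Lemma \ref{testlemma}}

In this section we write $\nu=\mu_\Phi^Q$ and $T=T(\nu,\Lambda)$. All of the tests use one observation. Let $\Omega\subset\R^3$, and let $B$ be a symmetric convex body containing $\{|z|\le1/\Lambda\}$. Suppose that

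(1) $\nu(z+B)\gtrsim m_B$ for all $z\in\Omega$;

(2) for each $z$, the set $\{t\in[1,2]:z/t\in\Omega\}$ is a union of $O(1)$ intervals of length $O(1/\tau)$.

\noindent Then $\nu_t*\chi_{3B}\gtrsim m_B$ on $t\Omega$. By (2), the sets $t\Omega$ have bounded overlap when the $t$ are $1/\tau$-separated. Hence
\begin{equation}\label{lower}
T^p\gtrsim m_B^p\,\cN(\tau)\,|\Omega|/|B| .
\end{equation}
Below, $\Omega$ is the image of a box under a semialgebraic map of bounded complexity. So the set in (2) splits into $O(1)$ intervals, on each of which the parameters of $z/t$ can be chosen as $C^1$ functions of $t$. To check (2), it suffices to bound the $t$-derivative of one parameter from below.

\subsection{Tests for $\cB_1$}

Let $\lambda$ and $\sigma$ be as in \eqref{B1}. For $0<\varrho\le1$, put
\[
\Omega_\varrho=\{\gamma(x)+y_2\gamma''(x)+y_3\gamma'''(x):\ |x|\le c\varrho,\ |y_2|\le c/(\lambda\sigma),\ |y_3|\le c/\lambda\}.
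\]
Its measure is $\approx\varrho/(\lambda^2\sigma)$. Along a ray $z/t$, the first coordinate shows that $\dot x=O(\tau_0)$. Take the product of the velocity with $\gamma'\times\gamma''$ and use \eqref{facts}. For small $c$ this gives $|\dot y_3|\approx\tau_0$. So (2) holds with $\tau=\lambda\tau_0$.

First take $\varrho=\sigma$, and let $B$ be a large multiple of the image of the unit ball under $G(0)D_\sigma$. Let $z\in\Omega_\sigma$ have parameter $x$. By \eqref{expand} and $w\le1/(\lambda\sigma)$, the set $z+B$ contains $\Phi(x',y)$ whenever $(x',y)\in Q$ and $|x'-x|\le c/(\lambda\sigma^2)$. So $m_B=1/(\lambda\sigma^2)$ and $|\Omega_\sigma|/|B|\approx\lambda\sigma^3$. By \eqref{lower},
\begin{equation}\label{t1}
T\gtrsim\sigma^{1-\frac3{p'}}\lambda^{-\frac1{p'}}\cN(\lambda\tau_0)^{\frac1p}.
\end{equation}

Next take $\varrho=1$ and $\sigma=\sigma_\lambda$, and let $B$ be a ball of radius $C/\lambda$. If $w\gg1/\lambda$, then $|c_2|\approx w$ by \eqref{facts}. Whether or not this is so, \eqref{expand} shows that (1) holds with $m_B=\sigma_\lambda/\lambda$. Since $|\Omega_1|/|B|\approx\lambda/\sigma_\lambda$, we get
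\begin{equation}\label{t2}
T\gtrsim(\sigma_\lambda/\lambda)^{\frac1{p'}}\cN(\lambda\tau_0)^{\frac1p}.
\end{equation}
For $p\le2$, the bounds \eqref{t1} and \eqref{t2} give $\cB_1\lesssim T$.

For $p\ge2$ we use \eqref{t1} at the frequency $\sigma^{-3}$, together with $\cN(\lambda\tau_0)\lesssim\lambda\sigma^3\cN(\sigma^{-3}\tau_0)$. This gives
\begin{equation}\label{t3}
T^p\gtrsim\sigma^{p-3}\lambda^{-1}\cN(\lambda\tau_0)\qquad\text{if }1\le\sigma^{-3}\le\min\{\lambda,\Lambda,\Lambda_0\}.
\end{equation}
Using \eqref{t3} for the given $\sigma$ and for $\sigma=1$, we again obtain $\cB_1\lesssim T$.

\subsection{Tests for $\cB_2$}

Let $R$ and $\lambda$ be as in \eqref{B2}. Suppose first that $p\ge2$. We have $m^2\le(\lambda k)^{-1}$, $\sigma\lesssim k$ and $\tau\lesssim\lambda\tau_0$. So the $p$-th power of the expression in \eqref{B2} is at most a constant times
\[
k^{\min\{p-3,1\}}\lambda^{-1}\cN(\lambda\tau_0).
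\]
This is $O(T^p)$ by \eqref{t3}. We apply \eqref{t3} with $\sigma=\min\{k,1\}$ if $p\le3$, which is allowed by \eqref{facts}, and with $\sigma=1$ if $p\ge3$.

Now let $p<2$, and use the Gauss coordinates. Let $s_0$ be the value of $s$ at the origin. For $\varrho\in\{\sigma,1\}$, put
\[
\Omega_\varrho=\{\Phi(s,y)+\varsigma\be_3:\ |s-s_0|\le c\varrho,\ |y|\le c,\ |\varsigma|\le c/\lambda\}.
\]
By \eqref{gauss}, $|\Omega_\varrho|\approx\varrho w/\lambda$. Along a ray we have
\[
-(\Phi+\varsigma\be_3)/t=\dot s\,\Phi_s+\dot y\,\Phi_y+\dot\varsigma\,\be_3 .
\]
The product with $\bn$ gives $t\dot\varsigma=-\bn\cdot\Phi-\varsigma$. Fix a small constant $c_1$, and take $c\ll c_1$.

If $h\ge c_1\tau_0/(\lambda w)$, then $|\dot\varsigma|\approx h$ and $\tau\approx\lambda h$. Otherwise $\dot\varsigma=O(c_1\tau_0)$, and we take the product with $\bb$. Since $\bb\cdot\Phi_s=0$, $\bb\cdot\Phi_y=O(w)$ and $|\bb\cdot\Phi|\approx\tau_0$, we get $|\dot y|\gtrsim\tau_0/w\approx\tau$. So (2) holds in both cases.

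In the coordinates $Z_j$ centred at $s_0$, let
\[
B=C\{|Z_1|\le(\lambda\varrho)^{-1},\ |Z_2|\le\sigma^2/(\lambda\vartheta\varrho^2),\ |Z_3|\le\lambda^{-1}\}.
\]
Since $\kappa\sigma^2\le\vartheta$, the box $B/C$ lies in a bounded multiple of $B_I$ for every $I$ within distance $\varrho$ of $s_0$. Let $z\in\Omega_\varrho$ have parameter $u=(s,y)$. By (a), the set $z+B$ contains $\Phi(u^{z'})$ for all $z'\in B/C$. These parameters fill a set of measure $\approx\lambda|B|/w$. Thus we may take
\[
m_B=m^2\sigma^2\varrho^{-3}\approx\lambda|B|/w,\qquad\text{and then}\qquad|\Omega_\varrho|/|B|\approx\varrho/m_B .
\]
By \eqref{lower}, $T\gtrsim m_B^{1/r}\varrho^{1/p}\cN(\tau)^{1/p}$. The factor $m_B^{1/r}\varrho^{1/p}$ equals $m^{2/r}\sigma^{1-2/r}$ for $\varrho=\sigma$, and $m^{2/r}\sigma^{2/r}$ for $\varrho=1$. Hence $\cB_2\lesssim T$. \hfill$\Box$

\section{Appendix}

Here we prove Lemma \ref{cells}. Let $\eta$ be a small positive power of $\delta$, to be chosen at the end. We begin with a regularity statement for semialgebraic functions.

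\begin{lemma}\label{holo}
Let $F$ be a semialgebraic function of bounded complexity on a subset of a fixed ball in $\R^2$. There is a semialgebraic set of bounded complexity and measure $O(\eta)$ with the following property. For each point $u$ of the domain outside this set, $F$ extends holomorphically to the bidisc of radius $c\eta$ about $u$, and $|F|\approx|F(u)|$ there.
\end{lemma}

\begin{proof}
The function $F$ satisfies a square-free equation $\sum_jp_j(u)F^j=0$ of bounded degree. Let $\Pi$ be the product of the nonzero $p_j$, the discriminant, and a nonzero polynomial that vanishes on the boundary of the domain and on the discontinuities of $F$.

For a polynomial $q$ of bounded degree, factorization on lines shows that $\{|\nabla q|>|q|/\eta\}$ has measure $O(\eta)$. Apply this to all derivatives of $\Pi$. Outside a set of measure $O(\eta)$ we get $|\partial^\alpha\Pi|\le\eta^{-|\alpha|}|\Pi|\ne0$ for all $\alpha$. Then $\Pi$ has no zeros on a bidisc of radius $2c\eta$, so $F$ extends to it.

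On the bidisc of half the radius, each nonzero $p_j$ is comparable to a constant. Hence every nonzero value of $F$ is comparable to one of the boundedly many numbers $|p_i(u)/p_j(u)|^{1/(j-i)}$. The claim follows by connectedness.
\end{proof}

\textbf{Step 1: Reduction to squares.} Up to a null set, $X$ is a union of $O(1)$ bands $\{g_1(x)<y<g_2(x)\}$. Discard the part where $g_2-g_1<\delta^3$, and split the rest according to the dyadic size of $g_2-g_1$. Apart from a set of measure $O(\delta^3)$, this writes $X$ as a union of $O(\log(1/\delta))$ sets $\mathcal T((0,1)^2)$. Each $\mathcal T$ is injective and semialgebraic of bounded complexity, and its Jacobian is comparable to a constant.

\textbf{Step 2: A generic foliation.} Fix one $\mathcal T$. For $\mathbf a\in[0,1]^4$, define on the sheared square
\[
\Phi(x,y)=\Psi\circ\mathcal T(x,\ y+a_1x+\dots+a_4x^4).
\]
Off a null set, $\Phi$ is an analytic immersion. Let $G=(\Phi_x,\Phi_{xx},\Phi_{xxx})$. Let $D_j$ be the Wronskian in $x$ of the first $j$ components of $\Phi_x$, with $D_0=1$.

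Regard $D_3=\det G$ as a function of $\mathbf a$ and of the point of $(0,1)^2$. It does not vanish on an open set. Otherwise the images of an open family of quartic arcs would be planar, so an open set of quadruples of points on the graph would be coplanar, and $\Psi$ would be affine. Hence, for almost every $\mathbf a$, all the $D_j$ are nonzero almost everywhere.

Write $\Phi_{xxxx}=G\mathbf A$ and $\Phi_y=G\mathbf c$. The components of $\Phi_x$ are annihilated by
\[
(\partial_x-\beta_3)(\partial_x-\beta_2)(\partial_x-\beta_1),\qquad\beta_j=\partial_x\log(D_j/D_{j-1}).
\]
By Lemma \ref{holo} and Cauchy's estimates, $|\mathbf A|\lesssim\eta^{-3}$ outside a set of measure $O(\eta)$.

Now fix a point of $(0,1)^2$ with abscissa $x_0$, and add $\theta((x-x_0)^4-x_0^4)$ to the quartic. At that point $G$ and $\mathbf c$ do not change, while $\mathbf A$ becomes $\mathbf A+24\theta\mathbf c$. So the set of $\mathbf a$ for which $|\mathbf A|\lesssim\eta^{-3}$ and $|\mathbf c|>\eta^{-4}$ at that point has measure $O(\eta)$. By Fubini's theorem, we can fix $\mathbf a$ so that $|\mathbf c|\le\eta^{-4}$ outside a set of measure $O(\eta)$.

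\textbf{Step 3: Construction of the cells.} Apply Lemma \ref{holo} to the components of $\Phi$ and $\mathbf c$, to the $D_j$, and to the functions listed in (C2). Let $\mathcal Z$ be the union of the exceptional sets and of $\{|\mathbf c|>\eta^{-4}\}$. It is semialgebraic of bounded complexity and has measure $O(\eta)$.

Let $u_0\notin\mathcal Z$. On a bidisc of radius $c\eta$ about $u_0$, we have $|\mathbf A|\lesssim\eta^{-3}$ and $|\mathbf c|\lesssim\eta^{-4}$. Differentiating $\Phi_y=G\mathbf c$ in $x$ gives $|G^{-1}G_y|\lesssim\eta^{-C}$, where $C$ is absolute. Rescale $x$ about $u_0$ by $\eta^2$ and $y$ by $\eta^{C+10}$, and put
\[
L=G(u_0)\operatorname{diag}(\eta^2,\eta^4,\eta^6).
\]
On the bidisc of radius $2$ in the new variables, the differential equations for $G$ give
\[
L^{-1}\Phi=v+(x,x^2/2,x^3/6)+O(\eta).
\]
Moreover, each function to which we applied Lemma \ref{holo} is constant there up to a factor $1+O(\eta)$.

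Finally, take the first component of $L^{-1}\Phi-v$ as the new variable $x$, keeping $y$. This multiplies each of the five functions in (C2) by $1+O(\eta)$, and changes $c_2$ by $O(\eta)(|c_2|+|c_3|)$. For small $\eta$ we obtain a cell of bounded complexity.

The square $Q$ corresponds to a subset of $X$, with a Jacobian comparable to a constant $c_\Phi$. This gives the first inequality of Lemma \ref{cells}. The complement of $\mathcal Z$ is covered by $O(\eta^{-C-12})$ of the squares $Q/2$.

\textbf{Step 4: Iteration.} The uncovered part of $\mathcal T((0,1)^2)$ lies in a semialgebraic set of bounded complexity and of relative measure $O(\eta)$. We repeat Steps 1--3 on this set. Take $\eta=\delta^{\epsilon/(2C+24)}$. After $O(1/\epsilon)$ rounds, every remaining set has measure $O(\delta^3)$. The complexities stay bounded in terms of $\epsilon$, and the exponent $C$ does not depend on them. The total number of cells is at most $\delta^{-\epsilon/2}$ times a power of $\log(1/\delta)$, and the discarded sets have total measure $O(\delta^2)$. This proves Lemma \ref{cells}. \hfill$\Box$

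\end{document}
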